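# Computing the crosscap number of a knot is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether a knot in S³ has crosscap number at most k is NP-complete. The crosscap number is NP-hard to approximate within some constant factor, even for hyperbolic knots. The equivariant Seifert genus of a strongly invertible knot is also NP-hard to compute and to approximate. In contrast, the decision problem for the ordinary genus lies in NP ∩ co-NP.

## 1. Introduction

A *spanning surface* for a knot K ⊂ S³ is a compact connected embedded surface with boundary K. The *crosscap number* cc(K) is the least first Betti number b₁ of a non-orientable spanning surface, with cc(unknot) = 0 [Cl]. Let b(K) be the least b₁ of any spanning surface. Then b ≤ cc ≤ b + 1, and cc = b when b is odd.

A *marked strongly invertible knot* (K,h,δ) consists of a knot K, a strong inversion h, and one of the two arcs δ into which K cuts Fix(h). Its *equivariant genus* g(K,h,δ) is the least genus of an h-invariant Seifert surface meeting Fix(h) in δ.

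### Previous results

The crosscap number has been determined for several families, including 2-bridge knots [HT] and alternating knots [AK]. For general knots, Burton and Ozlen [BO] gave an algorithm that finds it up to an error of one. Jaco, Rubinstein, Spreer and Tillmann [JRST] gave exact algorithms. To my knowledge, neither hardness nor membership in NP was known.

The closest hardness results allow either the ambient manifold or the number of components to vary.

* Bounding the genus of a knot in an arbitrary 3-manifold is NP-complete (Agol, Hass and Thurston [AHT]).
* Deciding whether a given non-orientable surface embeds in a given 3-manifold is NP-hard (Burton, de Mesmay and Wagner [BMW]).
* Bounding the Thurston complexity of an unoriented link in S³ is NP-complete (Lackenby [L2]).

These reductions encode truth assignments as homology classes. All spanning surfaces of a knot in S³ represent the same mod 2 class, so that choice is not available here. Indeed, the genus problem for knots in S³ lies in NP ∩ co-NP [AHT, L3].

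The known hardness results for the unlinking number and the crossing number also concern links with many components [KT, MRST, MSS]. For knots, hardness is known for invariants of another kind, such as colouring invariants [KS]. See [TT, §1.3] for a recent overview.

### New results

Write α(G) for the independence number of a graph G.

**Theorem 1.** *Let G be a simple graph with m edges and minimum degree at least 2, and put*

$$\beta(G)=12m+1-2\alpha(G).$$

*One can construct in polynomial time:*

*(a) a diagram of a knot with crosscap number β(G);*

*(b) a symmetric diagram of a marked strongly invertible knot with equivariant genus β(G);*

*(c) a diagram of a hyperbolic knot with crosscap number β(G).*

**Theorem 2.**

1. *Given a diagram of a knot K ⊂ S³ and an integer k, deciding whether cc(K) ≤ k is NP-complete. It remains NP-hard for hyperbolic knots.*
2. *Given a symmetric diagram of (K,h,δ) and an integer k, deciding whether g(K,h,δ) ≤ k is NP-hard.*
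3. *There is ε > 0 such that approximating either invariant within a factor 1 + ε is NP-hard. For cc this holds even for hyperbolic knots.*

Thus, unless NP = co-NP, neither invariant has polynomial-time checkable certificates for all sharp lower bounds. The ordinary genus does have such certificates.

### Method

Hirasawa, Hiura and Sakuma [HHS2, §4] compute the equivariant genera of 2-bridge knots in three steps. They confine an optimal surface to a handlebody with the knot on its boundary, or to its complement. They cut along discs meeting the knot twice. They then add up local contributions, computed from possibly non-orientable quotient surfaces.

We follow this scheme, with two changes. First, we also use discs meeting the knot four times. The surface has a choice at each such disc, and we arrange that optimising these choices is the independent set problem. Second, we obtain confinement from the way the handlebody is embedded in S³.

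Several other ingredients are borrowed. Counting circles over pairings is how genus is computed in free groups [Cu], and Heuer [He] proved that commutator length in free groups is NP-complete. Large companion knots are used as a penalty in [L2]. The parallel-arc argument in §5 is of a type familiar from Dehn surgery [Go].

### Conventions

We use two standard facts throughout.

* Surgering a spanning surface along a disc, and keeping the component that contains K, does not increase b₁.
* If a properly embedded surface S in an orientable 3-manifold is dual to ω ∈ H¹( · ; ℤ/2), then w₁(S) = ω|_S.

## 2. A curve on a handlebody

### Construction

Let H be G with every edge doubled. It has 2m edges, and every vertex has degree at least 4.

**Balls.** For a vertex v of H of degree d, take a ball B_v with d disjoint square *feet* placed along its equator. Label the corners of each foot NW, NE, SE, SW. Join NE of each foot to NW of the next foot to the east by an arc of latitude. Join SE to SW in the same way.

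**Thick handles.** For each edge uv of H, attach a 1-handle to a foot of B_u and a foot of B_v. Use each foot once, and keep the manifold orientable. Attach the handle with a quarter turn, so that the north and south sides of one foot correspond to the east and west sides of the other. Four parallel *strands* along the handle join corners to corners.

The arcs and strands form a closed 1-manifold on the boundary. There are 8m strands and each component contains at least two, so there are at most 4m components.

**Thin handles.** To add a thin handle, choose two small new feet on the spheres ∂B_v, each meeting the 1-manifold in a short arc. Attach a 1-handle to them, delete the two short arcs, and add two strands along the handle. The ends can be matched in two ways, and both can be realised with an orientable result.

First add at most 4m − 1 thin handles to merge all components into one curve. Orient this curve.

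Suppose now that we place new feet at the two ends of a subarc a of the curve. One of the two matchings keeps the curve connected. It reverses the direction of a, and the two new strands run in the same direction.

For each handle whose cocore has algebraic intersection number 0 with the curve, perform this operation with an arc a that contains one strand of that handle and no other strand. This changes the intersection number to ±2. Fewer than 6m handles are added in this step. Finally, repeat the operation with arcs containing no strand until there are exactly 10m thin handles.

The result is a handlebody W with 12m handles and a simple closed curve K ⊂ ∂W such that

$$\text{each cocore has even, nonzero algebraic intersection number with }K. \tag{1}$$

Property (1) is needed only in §5.

### States

A *state* σ is a choice, for every handle, of a partition of its strands into pairs. A thin handle has only one choice, and there are 14m pairs in total. Delete all strands, and join their endpoints at each foot according to σ. Let |σ| be the number of abstract circles obtained.

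**Lemma 3.** *The maximum of |σ| is 2m + 2α(G). It is attained by a state whose pairs can be drawn as disjoint chords in every foot.*

*Proof.* At a thin foot the pairing restores the deleted arc, so thin handles can be ignored. At a thick foot there are three pairings:

* *through*: NW–NE and SW–SE;
* *cap*: NW–SW and NE–SE;
* *cross*: NW–SE and SW–NE.

Because of the quarter turn, a thick handle is either cross at both ends, or through at one end and cap at the other.

A ball with j ≥ 1 caps carries exactly j circles, one between each cap and the next. A ball with no cap carries at most two circles, and exactly two if all its feet are through.

Let x be the number of cross handles, so that there are 2m − x caps. Let U be the set of vertices with no cap, and let e(U) be the number of edges of G inside U. Every edge of H inside U is cross, so x ≥ 2e(U). Hence

$$|\sigma|\le 2m-x+2|U|\le 2m+2\big(|U|-e(U)\big)\le 2m+2\alpha(G).$$

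The last inequality holds because deleting one endpoint of each edge inside U leaves an independent set.

Conversely, let U be a maximum independent set. Choose through at every thick foot of every vertex of U, and use no cross. This gives at least 2m + 2|U| circles. ∎

Given an embedding of W in S³, enlarge the cocore of each handle e slightly to a disc D_e whose boundary L_e lies outside W. Let L be the union of the L_e.

**Proposition 4.**

*(a) K bounds a connected properly embedded surface in W with b₁ = β(G).*

*(b) For every embedding of W in S³, every spanning surface for K disjoint from L has b₁ ≥ β(G).*

*Proof.* (a) Take the maximal state of Lemma 3. On each ∂B_v its circles are disjoint simple closed curves, so they bound disjoint discs in B_v. Add one band along the corresponding handle for each of the 14m pairs. The resulting surface has boundary K. Each component has boundary, so the surface is connected. Its Euler characteristic is 2m + 2α(G) − 14m = 1 − β(G).

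(b) Let S be such a surface, transverse to the discs D_e. Since S misses ∂D_e, the intersection S ∩ D_e is a compact 1-manifold with boundary K ∩ D_e. Its arcs define a state σ.

Cut S along these 14m arcs, ignoring closed curves of intersection. Each side of an arc lies on one side of D_e, so the resulting surface S′ has exactly |σ| boundary circles. Every component of S′ has boundary. Therefore

$$\chi(S)+14m=\chi(S')\le|\sigma|\le 2m+2\alpha(G).$$

This says that b₁(S) ≥ β(G). ∎

Call an embedding of W *confining* if K has a spanning surface disjoint from L with b₁ = b(K). Since β(G) is odd, Proposition 4 gives

$$cc(K)=b(K)=\beta(G)\quad\text{for every confining embedding.} \tag{2}$$

## 3. Confinement by knotting the handles

Let J be the connected sum of N ≥ 1 trefoils, and let E be its exterior.

**Lemma 5.** *Let F ⊂ E be a properly embedded surface without closed components, whose boundary consists of an odd number of essential curves. Then χ(F) ≤ 1 − N.*

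*Proof.* No component of F is a disc, so every component has χ ≤ 0. Join adjacent boundary curves in pairs by disjoint annuli in ∂E, leaving one curve γ. The component F₀ of the result that contains γ is a spanning surface for the knot γ, and χ(F₀) ≥ χ(F).

Write γ = pμ + qλ in terms of the meridian and longitude of J. Since γ bounds mod 2 in E, p is even. Hence q is odd.

Push γ into the solid torus V complementary to E. A Fox 3-colouring of J is a homomorphism π₁E → S₃ sending μ to a transposition τ. It sends λ to 1, because λ lies in the second derived subgroup.

The group H₁(V − γ) is free on λ and the meridian μ_γ, and μ = qμ_γ in it. As q is odd, setting μ_γ ↦ τ and λ ↦ 1 extends the colouring to the complement of γ. So γ has at least as many 3-colourings as J, namely 3^{N+1}.

It follows that the first homology of the double branched cover of γ needs at least N generators. This group is presented by the Gordon–Litherland matrix of F₀, which has size b₁(F₀) [GL]. Thus b₁(F₀) ≥ N. ∎

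**Lemma 6.** *Let K be a knot with b(K) < N, and let E₁,…,E_s be disjoint copies of E in S³ − K. Then K has a spanning surface with b₁ = b(K) that misses every E_i.*

*Proof.* We use induction on s, the case s = 0 being trivial.

Suppose first that an essential curve on some ∂E_i bounds a disc whose interior misses K and all the E_j. A regular neighbourhood of the union of E_i and this disc is bounded by a sphere. It is therefore a ball, and it misses K and the other E_j. By induction, some spanning surface with b₁ = b(K) misses the other E_j. An isotopy supported in a slightly larger ball moves this surface off E_i.

Now suppose there is no such disc. Among spanning surfaces with b₁ = b(K), choose S meeting the tori ∂E_i transversely in the fewest curves. We may assume there is at least one curve. All the curves are essential on the tori, since otherwise we could surger along an innermost disc.

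Cut S into pieces along these curves. No piece inside an E_i is a disc, because J is knotted. No piece outside is a disc, by our assumption and because the piece containing K has at least two boundary curves. So every piece has χ ≤ 0, and every union of pieces has

$$\chi\ \ge\ \chi(S)=1-b(K)>1-N.$$

By Lemma 5, each ∂E_i contains an even number of the curves. Replace S ∩ E_i by alternate annuli of ∂E_i, pushed slightly out of E_i. The component of the result containing K is a union of pieces and annuli. It has χ ≥ χ(S) and misses every E_i. ∎

**Proof of Theorem 1(a).** Embed W using a drawing of its spine in the plane with polynomially many crossings. Then tie a local copy of J in every handle, with N = 12m + 2. The knot K follows each handle in two or four parallel strands, so a diagram of K can be written down in polynomial time.

Each local knot lies in a ball, and these balls are disjoint. Removing a neighbourhood of the knotted handle from its ball leaves a copy E_e of E. We can place the cocore so that L_e ⊂ E_e.

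By Proposition 4(a), b(K) ≤ β(G) < N. By Lemma 6 the embedding is confining, and (2) applies. ∎

## 4. The equivariant genus

Let (K̃,h,δ) be a marked strongly invertible knot. In the quotient S³/h ≅ S³, let O be the image of Fix(h), let δ′ be the image of δ, and let K′ be the image of K̃ ∪ δ. Then K′ is a knot. We use the following result.

**Proposition 7** ([HHS1, Proposition 4.1]). *The genus g(K̃,h,δ) is the least b₁ of a spanning surface S for K′ such that S ∩ O = δ′ and w₁(S)(z) ≡ lk(z,O) mod 2 for every loop z in the interior of S.*

**Proof of Theorem 1(b).** Since H₂(W;ℤ/2) = 0, all properly embedded surfaces in W with boundary K are dual to the same class ω ∈ H¹(W;ℤ/2). On a loop in ∂W, the value of ω is the mod 2 intersection number with K. So ω can be computed in polynomial time, without knowing a maximum independent set. Represent it by a cochain that assigns ω_e ∈ {0,1} to each handle e.

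Let O be the vertical axis in ℂ × ℝ, together with ∞. Carry out the embedding of §3 in the complement of O, routing handle e exactly ω_e times around O. Then lk( · ,O) ≡ ω on W, and b(K) = β(G).

Attach a band outside W from a short arc of K to a short segment δ′ of O, with the band meeting O only in δ′. Pushing K across the band gives an isotopic knot K′ = κ ∪ δ′, where the arc κ meets O only at its endpoints.

Take the double branched cover (ζ,t) ↦ (ζ²,t), with deck involution h. Let K̃ be the preimage of κ, and let δ be the preimage of δ′. Vertical projection gives a symmetric diagram of K̃ with twice as many crossings as κ, plus one at the origin.

By Proposition 7, g(K̃,h,δ) ≥ b(K′) = β(G). The surface of Proposition 4(a), extended by the band, meets O in δ′ and has w₁ = ω ≡ lk( · ,O). Proposition 7 therefore gives equality. ∎

## 5. Hyperbolic knots

For j ≥ 3, the exterior of Suzuki's Brunnian graph θ_j is a compact hyperbolic manifold with totally geodesic boundary [PZ, U]. This graph has two vertices, j edges, and an explicit diagram with O(j) crossings.

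Let g be the genus of W. Embed W as a regular neighbourhood of θ_{g+1} as follows. The balls and the handles of a spanning tree form a ball, which we place along one edge. The remaining g handles follow the other edges. This gives, in polynomial time, a diagram of K ∪ L. Let c be its number of crossings.

Let W⁺ be the union of W with an outer collar, chosen so that L ⊂ ∂W⁺, and let X be the exterior of W⁺. Then X is irreducible and has incompressible boundary. It contains no incompressible torus, and every incompressible annulus in it is boundary-parallel.

**Lemma 8.** *The exterior M of K ∪ L is hyperbolic.*

*Proof.* The surfaces R = ∂W ∩ M and P = ∂W⁺ ∩ M cut M into copies of W, ∂W × I and X. The curves L_e cut ∂W⁺ into spheres with at least four holes each. So they are essential and pairwise non-parallel.

We first show that R is incompressible in W, by Whitehead's cut-vertex argument. On each ∂B_v, the feet and the arcs of K form a graph. It is a subdivided doubled cycle, so it is connected and has no loop or cut vertex.

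Take a compressing disc for R whose boundary meets the cocores minimally. If its boundary misses the cocores, it is trivial in R, because these graphs are connected. Otherwise an outermost arc gives an arc on some ∂B_v that runs from a foot to itself and misses K. Since there is no cut vertex, all other feet lie on one side of this arc. Since there is no loop, the other side misses K. We can then reduce the intersection with the cocores, a contradiction.

The curve K is essential on ∂W by (1). It follows that P and R are incompressible in the pieces on both sides, and that M is irreducible.

Let T be an incompressible torus in M meeting P ∪ R minimally. None of the three pieces contains an incompressible torus. So T is cut into incompressible annuli, none of them parallel into P ∪ R. These annuli have the following forms.

* An annulus in X is boundary-parallel.
* An annulus in W is boundary-parallel if its boundary curves are parallel to K. Otherwise a boundary compression would produce an essential disc that can be isotoped off K.
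* An annulus in ∂W × I is vertical or boundary-parallel.

Each boundary-parallel annulus is parallel across exactly one curve of K ∪ L. We say that it *goes round* that curve.

If T meets P, then one of its annuli lies in X and goes round some L_e. The next annulus is not vertical, since a curve in R isotopic to the boundary of a cocore would compress R. So it also goes round L_e. Continuing, we find that all the annuli go round L_e.

If T misses P, then its annuli in ∂W × I go round K, and hence so do its annuli in W. In either case T is peripheral.

Finally, M is not Seifert fibred. It has nonempty boundary and contains a closed incompressible surface of genus g ≥ 2, parallel to ∂X. Thurston's hyperbolisation theorem now applies. ∎

Put n = 1000cm. Re-embed W by inserting n full twists in every handle, and call the resulting knot K_n. It has a diagram of polynomial size. The exterior of K_n ∪ L is again M. On the torus T_e = ∂N(L_e), the new meridian is γ_e = μ_e ± nλ_e.

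Orient the untwisted link K ∪ L. Let F ⊂ M be a Seifert surface for it, without closed components and with maximal Euler characteristic. Seifert's algorithm shows that −χ(F) ≤ c.

The surface F is two-sided and incompressible. By Lemma 8 no component is a disc or an annulus, so F is also boundary-incompressible. Hence no essential arc of F is homotopic into ∂M with its endpoints fixed.

The slope of F on T_e is φ_e = λ_e − lk(K,L_e)μ_e. By (1), its intersection number with γ_e is

$$\Delta(\varphi_e,\gamma_e)=|1\pm n\,\mathrm{lk}(K,L_e)|\ge n. \tag{3}$$

**Lemma 9.** *K_n is hyperbolic.*

*Proof.* Choose horocusps in M on which the shortest slopes have length 1. By Shimizu's lemma they are embedded and disjoint. Each cusp torus has area at least √3/2.

The boundary of an essential surface has length at most 6|χ| on an embedded horocusp [Ag, Theorem 5.1]. So φ_e has length at most 6c. By (3), γ_e has length at least n(√3/2)/(6c) > 6. Filling along slopes of length greater than 6 gives a hyperbolic manifold, by [Ag, L1] and geometrisation. ∎

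**Lemma 10.** *The twisted embedding is confining.*

*Proof.* By Proposition 4(a), b(K_n) ≤ 12m. Among spanning surfaces with b₁ = b(K_n), choose S transverse to L with |S ∩ L| minimal. Put S° = S ∩ M. Arrange that S° and F are transverse and that their boundaries are straight curves on the flat tori of ∂M. Subject to these conditions, minimise the number of closed curves in S° ∩ F.

Suppose that S meets L. Choose e maximising p = |S ∩ L_e|. By (1), p is even, so p ≥ 2. Also

$$0<-\chi(S^\circ)\le 12m+12mp\le 24mp.$$

By (3), at least np oriented arcs of S° ∩ F start on T_e.

We claim that each of these arcs is essential in F. Suppose one cuts off a disc of F. This disc contains no closed curve of intersection, since surgery along an innermost one would contradict minimality. An outermost arc in it therefore cuts off a disc whose interior misses S. The boundary of that disc runs along T_e between two consecutive curves of ∂S°, which are distinct because p ≥ 2. It is thus a Whitney disc that removes two points of S ∩ L, a contradiction.

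So none of the arcs is homotopic into ∂M. In particular, they are all essential in S° as well.

In a surface whose components have χ < 0, disjoint essential oriented arcs fall into at most 6|χ| isotopy classes. Since

$$np>(6c)(6\cdot 24mp),$$

there are two of our oriented arcs a and a′, with different initial points, that are isotopic both in F and in S°.

The two isotopies move the initial point along paths in ∂F and in ∂S°. Together these paths form a loop u on T_e. This loop is nontrivial, because two lines of different slopes in the universal cover of T_e meet only once.

The isotopies also show that u is homotopic in M to a·u′·a⁻¹, where u′ is a loop in ∂M. So the horoballs at the two ends of a lift of a to ℍ³ are preserved by the same parabolic element. They therefore coincide, and a is homotopic into ∂M. This is a contradiction. ∎

Theorem 1(c) follows from Lemmas 9 and 10 together with (2).

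## 6. Membership in NP

Unknottedness is in NP [HLP], so we may assume that K is knotted. Let M now denote its exterior, and let ω be the nonzero class in H¹(M;ℤ/2).

Take a triangulation of M and a normal curve γ ⊂ ∂M that meets each edge at most once. The *weight* of a surface is its number of intersections with the edges. If F and T are transverse surfaces, the *patches* are the pieces into which F ∩ T cuts them.

We use the following standard results of normal surface theory. See [Ma, Chapter 3 and §4.1], with the 1-skeleton of ∂M as boundary pattern, and compare [JO] and [L2, §2].

**(N1)** Let S be a connected, geometrically incompressible surface, possibly one-sided, with ∂S = γ. Suppose S has least weight in its isotopy class rel γ. Then S may be taken normal. If it is not fundamental, it is a Haken sum F + T of connected normal surfaces, where ∂F = γ, T is closed, and no patch is a disc.

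**(N2)** If the regular switch along one curve of F ∩ T is replaced by the other switch, then the weight of the resulting surface can be reduced by an isotopy rel γ.

Call a spanning surface *optimal* if it has b₁ = b(K) and, in the case cc(K) = b(K), is non-orientable. The next lemma is an analogue of [JRST, Theorem 1] that does not need an efficient triangulation.

**Lemma 11.** *If γ bounds an optimal surface, then it bounds an optimal fundamental surface.*

*Proof.* Let S be an optimal surface with boundary γ and least weight. It is incompressible, because b₁(S) = b(K). Suppose it is not fundamental, and write S = F + T as in (N1).

All patches have χ ≤ 0, so χ(T) ≤ 0 and χ(F) ≥ χ(S). As F is a spanning surface, we get b₁(F) = b(K), and T is a torus. The surface F has smaller weight than S, so it is not optimal. Therefore S is non-orientable and F is orientable. In particular, ω vanishes on F.

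The curves c₁,…,c_r of F ∩ T cut T into annuli. Each c_i gives two *trace curves* on S, and the trace curves cut S into the patches. The patches are orientable. So S contains an orientation-reversing loop z that crosses each trace curve at most once, and ω(z) = 1. Regard z as a loop in F ∪ T that meets each c_i only at a chosen base point.

Suppose that for some i the loop z crosses both trace curves of c_i, or neither. Change the switch at c_i. The mod 2 cycle z is still carried by the new surface, which is therefore non-orientable. Its closed components are orientable and have χ ≤ 0. So its component containing γ is optimal. By (N2) this component can be given smaller weight than S, a contradiction.

Hence z crosses exactly one trace curve of each c_i. It follows that r is even and that z runs once across every second annulus of T. Let A be the union of these annuli. Let Y be the side of T not containing ∂M, and put

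$$F'=(F-\operatorname{int}Y)\cup A,\qquad F''=(F\cap Y)\cup A.$$

The component of F′ containing γ is a spanning surface with χ ≥ χ(F) − χ(F ∩ Y). Since b₁(F) = b(K), this forces χ(F ∩ Y) = 0. So F ∩ Y consists of annuli.

The arcs of z in A can therefore be joined across the annuli of F ∩ Y to form a cycle z″ in F″. The surface F″ can be pushed off F′, which is dual to ω, so ω(z″) = 0. The mod 2 cycle z + z″ lies in F, so ω(z + z″) = 0. This gives ω(z) = 0, a contradiction. ∎

**Proposition 12.** *Deciding whether cc(K) ≤ k is in NP.*

*Proof.* Suppose the given diagram has c crossings. By the Gordon–Litherland formula [GL], the boundary slope of a spanning surface S has absolute value at most 2(|sign K| + b₁(S)). For an optimal surface this is at most 4c.

Given an integer slope in this range, add kinks to the diagram until it is the blackboard framing. As in [L2, §2], we can then construct in polynomial time a triangulation of M and a normal curve γ of that slope meeting each edge at most once.

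The certificate consists of such a slope and the coordinates of a normal surface S. Using the algorithm of [AHT], the verifier checks in polynomial time that S is connected with boundary γ, and computes its Euler characteristic and orientability. It accepts if b₁(S) ≤ k − 1, or if b₁(S) ≤ k and S is non-orientable. In either case cc(K) ≤ k.

Conversely, if cc(K) ≤ k, then the surface given by Lemma 11 is accepted. Its coordinates have polynomially many digits, because it is fundamental [HLP]. ∎

## 7. Proof of Theorem 2

For cubic graphs, deciding whether α(G) ≥ t is NP-hard. There is also η > 0 such that estimating α(G) with relative error at most η is NP-hard [AlK, CC].

We have α(G) ≥ t if and only if β(G) ≤ 12m + 1 − 2t. So Theorem 1 gives the hardness statements in parts 1 and 2. Proposition 12 completes part 1.

A cubic graph has 2m/3 vertices, and at least a quarter of them form an independent set. Thus α(G) ≥ m/6 and β(G) ≤ 72α(G). If |y − β(G)| ≤ εβ(G), then (12m + 1 − y)/2 differs from α(G) by at most 36εα(G). Taking ε = η/36 proves part 3. ∎
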